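# Near-Optimal Equilibria in Polynomial Time: Concave Fisher Markets and Matching Markets with Endowments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Competitive equilibria are PPAD-hard to compute in one-sided matching markets, and in Fisher markets with very simple concave utilities. We show that this hardness concerns only the last few percent of each agent's utility. We give deterministic polynomial time algorithms for the following.

1. Market-clearing prices for a Fisher market with arbitrary monotone concave utilities, at which every agent receives at least $23/24$ of her optimal utility. The previous guarantee was $1/2$.
2. The same for Arrow-Debreu markets, with guarantee $10/11$, for a class that includes all separable concave utilities and all matching utilities.
3. A Pareto optimal lottery in the $11/10$-approximate core of a one-sided matching market with arbitrary endowments and arbitrary cardinal utilities.
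4. An allocation of divisible public goods in the $24/23$-approximate core. The previous factor was $e/(e-1)$.

All four results come from one operation, which averages a utility function along rays from the origin. This changes the value of the demanded bundle very little, yet it makes demand monotone.

## 1 Introduction

This paper asks how much of a competitive equilibrium survives when it must be computed in polynomial time. The question is pressing in one-sided matching markets, where equilibria serve as mechanisms. The Hylland-Zeckhauser (HZ) mechanism [15] sells probability shares of goods to agents with equal budgets. Garg, Tröbst and Vazirani [13] studied its Arrow-Debreu version, ADHZ, in which the agents own the goods initially. They showed that approximate equilibria exist and are Pareto optimal, approximately individually rational and approximately core stable. Their algorithm, however, requires each agent to have only two utility values.

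That restriction has turned out to be essential for accurate equilibria: HZ is PPAD-hard with three values [22]. The usual tractable substitute is Nash bargaining [14], or equivalently the maximization of Nash welfare. In a Fisher market it supports prices at which each agent gets half of her optimal utility [12]. Deligkas, Fearnley, Hollender and Melissourgos [9] showed that some constant loss is unavoidable, assuming the PCP conjecture for PPAD, a proof of which has since been announced [21]. This left the achievable fraction anywhere between $1/2$ and almost $1$.

We obtain the following results. In the first two, budgets and market clearing hold exactly.

**1).** For Fisher markets with arbitrary monotone concave utilities, given by value oracles, the fraction $23/24>0.958$ can be achieved in polynomial time (Theorem 12).

**2).** For Arrow-Debreu markets, the fraction $10/11>0.909$ can be achieved whenever each utility is a sum of concave functions of nonnegative linear forms (Theorem 14). This covers separable piecewise-linear concave (SPLC) utilities and matching utilities. We know of no earlier constant guarantee for exchange markets in either class.

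**3).** For every ADHZ market we compute a Pareto optimal lottery over perfect matchings such that no coalition can improve all of its members by a factor above $11/10$. With equal endowments the factor is $24/23$. With factor $4/3+\epsilon$ we can also ensure that no agent loses more than an $\epsilon$ fraction of the utility of her endowment (Corollary 15).

**4).** For divisible public goods with monotone concave utilities, we compute an allocation in the $24/23$-approximate core (Theorem 13). Nash welfare gives the factor $2$ [20], and Pyne and Verma [23] recently obtained $e/(e-1)\approx1.58$.

**The method:** We replace a utility $u$ by
$$H(x)=\int_0^Z z^{r-2}\,u(zx)\,dz .$$
Along any ray, the slope of $H$ decays no faster than $s^{-r}$, however sharp the kinks of $u$ are. For $r=4$ this is the condition under which Mitjushin and Polterovich [19] proved that demand is monotone in prices. For $r=2$ and the utilities of result 2, the market is monotone in the square roots of prices, even though incomes move with prices. In both cases a price adjustment process finds an approximate equilibrium for the smoothed utilities. The main point is that a bundle which is optimal for $H$ is nearly optimal for $u$.

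**Limitations:** We do not prove that our constants are optimal. Also, the prices we compute for matching markets allow free disposal: an agent may buy more than one unit and consume only the best unit. They therefore need not form an approximate HZ equilibrium in the sense of [4, 17]. The guarantees in result 3 concern the lottery itself and hold in the standard model.

### 1.1 Related Results

Vazirani and Yannakakis [26] gave a polynomial time algorithm for HZ under dichotomous utilities. Chen, Chen, Peng and Yannakakis [4] proved PPAD-hardness at inverse polynomial accuracy, and Braverman, Liu, Xue and Zhou [1] extended this to constant accuracy under the PCP conjecture for PPAD. With endowments, exact equilibria may not exist [15]. Relaxed notions are shown to exist in [10, 13, 2]. Tröbst and Vazirani [24] proved that Nash bargaining is envy-free and incentive compatible up to a factor $2$. For SPLC utilities, PPAD-hardness was shown in [3] for exchange markets and in [5, 25] for Fisher markets.

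The closest algorithmic work is by Liu, Tao and Yan [17]. They prove that exact HZ is FIXP-complete, and they compute an HZ equilibrium with additive error $0.0755211+\delta$ in both utility and spending, for utilities in $[0,1]$. Like us, they solve a monotone variational inequality, using weights designed for unit-demand agents with equal budgets. Their result needs no disposal. Ours is multiplicative and applies to general utilities and to endowments. Neither implies the other.

Several of our ingredients are known. Lemma 7 is the theorem of Mitjushin and Polterovich [19], for which we give a short proof that needs no second derivatives. Codenotti, McCune and Varadarajan [7] used monotone demand to compute Fisher equilibria. Square roots of prices appear in the convex program of Codenotti, McCune, Penumatcha and Varadarajan [6] for CES exchange markets. Averaging a function over rescalings of its argument resembles the non-oblivious local search of Filmus and Ward [11]. Lemma 10 combines online gradient ascent [27] with Minty's argument [18]. Our contribution is to show that general utilities can be brought within reach of these tools at a loss of a few percent.

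## 2 The Market Models

There is a set $A$ of $n$ agents and a set $G$ of $m$ divisible goods, with one unit of each. We write $\mathbf 1$ for the all-ones vector and compare vectors coordinatewise.

A *utility function* is a continuous, concave, nondecreasing map $u:\mathbb R^m_{\ge0}\to\mathbb R_{\ge0}$ with $u(0)=0$. It is given by an oracle that returns $u(x)$, for rational $x$, up to a factor $1\pm2^{-k}$ in time polynomial in $k$ and the size of $x$. Concavity gives
$$u(sx)\ge s\,u(x)\ \text{ for } 0\le s\le1,\qquad u(sx)\le s\,u(x)\ \text{ for } s\ge1. \tag{1}$$
An agent whose utility is identically zero is content with any bundle, so we give her the utility $\sum_jx_j$ instead. Then $u_i(\omega\mathbf 1)>0$ for every agent $i$ and every $\omega>0$.

**Definition 1.** In a *Fisher market*, agent $i$ has a rational budget $b_i>0$. In an *Arrow-Debreu market*, she has a rational endowment $e_i\ge0$, where $\sum_ie_i=\mathbf 1$, and her budget at prices $p$ is $b_i=p\cdot e_i$. An *$\alpha$-approximate equilibrium* consists of prices $p>0$ and bundles $x_i\ge0$ with the following properties.

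1. The market clears: $\sum_ix_i=\mathbf 1$.
2. Each agent spends her budget: $p\cdot x_i=b_i$.
3. Each bundle is nearly optimal: $\alpha\,u_i(x_i)\ge\max\{u_i(y): y\ge0,\ p\cdot y\le b_i\}$.

Small errors in the first two conditions can be moved into the third.

**Lemma 2.** *Let $p>0$, $\beta\ge0$ and $\sum_ib_i=\sum_jp_j$. Suppose that $\sum_i\hat x_i\le(1+\beta)\mathbf 1$ and that $p\cdot\hat x_i\le(1+\beta)b_i$ for all $i$. Then we can compute bundles $x_i$ that satisfy conditions 1 and 2 and have $u_i(x_i)\ge u_i(\hat x_i)/(1+\beta)$.*

*Proof.* Divide every bundle by $1+\beta$ and use (1). The value of the unsold goods now equals the total unspent money. Split the unsold goods among the agents in proportion to their unspent money. ∎

**Definition 3.** A utility function is a *ridge sum* if it is a finite sum $u(x)=\sum_k\phi_k(a_k\cdot x)$, where each $a_k\ge0$ is a nonzero vector and each $\phi_k$ is a utility function of one variable.

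Our algorithms never need to know this decomposition.

In an *ADHZ market* we have $m=n$, agent $i$ has a rational value $v_{ij}\ge0$ for good $j$, and the endowments form a fractional perfect matching. An outcome is a fractional perfect matching $x$, which gives agent $i$ utility $v_i\cdot x_i$. By the Birkhoff-von Neumann theorem it can be implemented as a lottery over perfect matchings.

**Definition 4.** An outcome is *$\alpha$-core stable* if no nonempty coalition can divide its own endowment, with at most one unit per member, so that every member $i$ gets utility more than $\alpha\,v_i\cdot x_i$. It is *$\epsilon$-individually rational* if $v_i\cdot x_i\ge(1-\epsilon)\,v_i\cdot e_i$ for all $i$.

These are the notions of [13], where $\alpha$ is written as $1/(1-\epsilon)$. We extend an agent's utility to all bundles by letting her keep the best unit:
$$u_i(x)=\max\Big\{v_i\cdot y:\ 0\le y\le x,\ \sum_jy_j\le1\Big\}=\sum_{k\ge1}(s_k-s_{k-1})\min\Big\{1,\sum_{j:\,v_{ij}\ge s_k}x_j\Big\}. \tag{2}$$
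Here $s_0=0$, and $s_1<s_2<\cdots$ are her distinct positive values. The second expression follows by choosing $y$ greedily, and it shows that $u_i$ is a ridge sum.

## 3 Smoothing a Utility Function Along Rays

For $r\in\{2,4\}$ and $Z\in[1,2]$, the *smoothing* of a utility function $u$ is
$$H(x)=\int_0^Zz^{r-2}\,u(zx)\,dz .$$
It is again a utility function.

Call $u$ *regular* if $u(x)=\bar u(x)+\kappa\sum_j\sqrt{x_j}$ for some utility function $\bar u$ and some $\kappa>0$. In that case $H$ is the smoothing of $\bar u$ plus $\kappa'\sum_j\sqrt{x_j}$, where $\kappa'\ge\kappa/4$. So $H$ is strictly concave and strictly increasing. For $p>0$, define the *smoothed demand* $d(p)$ as the unique maximizer of $H$ on $\{x\ge0:p\cdot x\le1\}$. Then $p\cdot d(p)=1$. Also $d(p)>0$, because the square root has infinite slope at zero.

### 3.1 The Loss Due to Smoothing

**Lemma 5.** *Let $u$ be regular, $p>0$, and $y\ge0$ with $p\cdot y\le1$. Then $u(y)\le(1+\delta)\,u(d(p))$, where*

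- *$\delta=0.0433$ if $(r,Z)=(4,\,1.25)$, and*
- *$\delta=0.0996$ if $(r,Z)=(2,\,1.59)$.*

*Proof.* Let $x=d(p)$ and $\psi(z)=u(zx)$. Write $u'(w;h)$ for the one-sided derivative of $u$ at $w>0$ in direction $h$. By optimality, $H(x+t(y-x))\le H(x)$ for $0<t\le1$. Difference quotients of a concave function increase as $t\downarrow0$, so monotone convergence gives
$$\int_0^Zz^{r-1}\,u'(zx;\,y-x)\,dz\le0 .$$
The derivative of a concave function is superadditive in the direction. Hence, wherever $\psi$ is differentiable,
$$u'(zx;\,y-x)\ \ge\ u'(zx;\,y-zx)+u'(zx;\,(z-1)x)\ \ge\ u(y)-\psi(z)+(z-1)\psi'(z).$$
Let $M(z)=(z/Z)^r$, a distribution function on $[0,Z]$. The last two displays give
$$u(y)\le\int_0^Z\big[\psi(z)+(1-z)\psi'(z)\big]\,dM(z). \tag{3}$$

It remains to bound the right side by $(1+\delta)\psi(1)$. Both quantities are linear in $\psi$. On $[0,Z]$ we can write $\psi(z)=\int\min\{z,t\}\,d\nu(t)$ for a nonnegative measure $\nu$ on $(0,Z]$. By Tonelli's theorem it suffices to treat $\psi(z)=\min\{z,t\}$. Then the integrand in (3) is $1$ for $z<t$ and $t$ for $z>t$, so we must show that
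$$M(t)+t\,(1-M(t))\le(1+\delta)\min\{1,t\}.$$

For $t\le1$ this reads $t^{r-1}(1-t)/Z^r\le\delta$. The left side is at most $27/625=0.0432$ in the first case, and at most $1/(4\cdot1.59^2)<0.0989$ in the second.

For $1\le t\le Z$ it reads $(t-1)(Z^r-t^r)/Z^r\le\delta$. Bounding $t^r$ below by its tangent at a point $t_0$ gives $Z^r-t^r\le c_0-c_1(t-1)$, where
$$c_1=rt_0^{r-1},\qquad c_0=Z^r-t_0^r+c_1(t_0-1).$$
So the left side is at most $c_0^2/(4c_1Z^r)$. In the first case take $t_0=9/8$. Then $c_0<1.5516$, $c_1>5.6953$ and $Z^4>2.4414$, and the bound is below $0.0433$. In the second case take $t_0=1.31$. Then $c_0=1.6242$, $c_1=2.62$ and $Z^2=2.5281$, and the bound is below $0.0996$. ∎

### 3.2 Monotonicity of Smoothed Demand

Concavity bounds $H$ from above by its tangents. Smoothing supplies a lower bound along rays.

**Lemma 6.** *Let $H$ be the smoothing of any utility function, and fix $x\ge0$. The map $s\mapsto H(sx)$ is differentiable for $s>0$. If $\lambda$ is its derivative at $s=1$, then*
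$$H(sx)\ \ge\ H(x)+\frac{\lambda}{r-1}\big(1-s^{1-r}\big)\qquad\text{for all } s>0 .$$

*Proof.* With $\psi(z)=u(zx)$, a change of variable gives
$$H(sx)=s^{1-r}\int_0^{sZ}z^{r-2}\psi(z)\,dz .$$
This is differentiable because $\psi$ is continuous, and $\lambda=Z^{r-1}\psi(Z)-(r-1)H(x)$. Since $\psi$ is nondecreasing, both for $s\ge1$ and for $s\le1$ we have
$$\int_Z^{sZ}z^{r-2}\psi(z)\,dz\ \ge\ Z^{r-1}\psi(Z)\,\frac{s^{r-1}-1}{r-1}.$$
Therefore $H(sx)\ge s^{1-r}H(x)+\big(H(x)+\frac{\lambda}{r-1}\big)(1-s^{1-r})$, which is the claim. ∎

**Lemma 7.** *If $r=4$ and $u$ is regular, then $(p-q)\cdot(d(p)-d(q))\le0$ for all $p,q>0$.*

*Proof.* Let $x=d(p)$ and $y=d(q)$. Since $p\cdot x=q\cdot y=1$, we must show that $p\cdot y+q\cdot x\ge2$.

By Lagrangian duality there are $\lambda,\mu>0$ such that, for all $w\ge0$,
$$H(w)\le H(x)+\lambda(p\cdot w-1),\qquad H(w)\le H(y)+\mu(q\cdot w-1).$$
Taking $w$ on the rays through $x$ and $y$ shows that $\lambda$ and $\mu$ are the derivatives of Lemma 6 at $x$ and $y$. So for all $s,t>0$,
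$$H(y)+\tfrac{\mu}{3}(1-t^{-3})\ \le\ H(ty)\ \le\ H(x)+\lambda(t\,p\cdot y-1),$$
$$H(x)+\tfrac{\lambda}{3}(1-s^{-3})\ \le\ H(sx)\ \le\ H(y)+\mu(s\,q\cdot x-1).$$
Put $\theta=(\lambda+\mu)/2$, $t=\theta/\lambda$ and $s=\theta/\mu$. Adding the two lines gives
$$\tfrac83\,\theta\ \le\ \theta\,(p\cdot y+q\cdot x)+\frac{\lambda\mu(\lambda^2+\mu^2)}{3\theta^3}.$$
Since $(\lambda+\mu)^4-8\lambda\mu(\lambda^2+\mu^2)=(\lambda-\mu)^4\ge0$, the last term is at most $\frac23\theta$. The claim follows. ∎

When budgets depend on prices we need a stronger inequality. Write $\sqrt{pq}$ for the vector with entries $\sqrt{p_jq_j}$.

**Lemma 8.** *Let $r=2$ and let $u$ be a regular ridge sum. For $p,q>0$ put $x=d(p)$ and $y=d(q)$. Then $\sqrt{pq}\cdot(x+y)\ge2$. Moreover, if $H(x)\ge H(y)$, then $\sqrt{pq}\cdot x\ge1$.*

*Proof.* We have $H(w)=\sum_k\Phi_k(a_k\cdot w)$, where $\Phi_k$ is the smoothing of $\phi_k$. By Lemma 6 in one variable, $\Phi_k$ is differentiable on $(0,\infty)$. Put
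$$X_k=a_k\cdot x,\quad Y_k=a_k\cdot y,\quad g_k=\Phi_k'(X_k),\quad h_k=\Phi_k'(Y_k).$$
Since $x,y>0$, the first-order conditions give $\lambda,\mu>0$ with
$$\lambda p=\sum_kg_ka_k,\qquad \mu q=\sum_kh_ka_k .$$
Taking inner products with $x$ and $y$ gives $\lambda=\sum_kg_kX_k$ and $\mu=\sum_kh_kY_k$.

For every $s>0$, Lemma 6 and concavity give
$$\Phi_k(X_k)+g_kX_k(1-1/s)\ \le\ \Phi_k(sX_k)\ \le\ \Phi_k(Y_k)+h_k(sX_k-Y_k).$$
Rearranging and taking the infimum over $s$,
$$\Phi_k(X_k)-\Phi_k(Y_k)+g_kX_k+h_kY_k\ \le\ 2X_k\sqrt{g_kh_k}.$$
By Cauchy-Schwarz, $\sum_ka_{kj}\sqrt{g_kh_k}\le\sqrt{\lambda\mu\,p_jq_j}$ for every good $j$. Summing the previous display over $k$ therefore gives
$$H(x)-H(y)+\lambda+\mu\ \le\ 2\sqrt{\lambda\mu}\ \big(\sqrt{pq}\cdot x\big).$$
As $\lambda+\mu\ge2\sqrt{\lambda\mu}$, we obtain
$$\sqrt{pq}\cdot x\ \ge\ 1+\frac{H(x)-H(y)}{2\sqrt{\lambda\mu}} .$$
This proves the second claim. Adding the same inequality with the roles of $x$ and $y$ exchanged proves the first. ∎

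### 3.3 Computing with Smoothed Demand

Budgets and endowments may differ by exponential factors, so we measure each agent's bundle in her own unit $\omega_i>0$. Define
$$\bar u_i(\xi)=\frac{u_i(\omega_i\xi)}{u_i(\omega_i\mathbf 1)},\qquad V_i(q)=\max\{\bar u_i(\xi):\xi\ge0,\ q\cdot\xi\le1\}.$$
Fix an integer $L\ge m$ and a rational $\eta\in(0,1/2]$. Let $H_i$ and $d_i$ be the smoothing and the smoothed demand of the regular utility
$$\tilde u_i(\xi)=\bar u_i(\xi)+\frac{\eta}{L^4}\sum_j\sqrt{\xi_j}.$$
If $u_i$ is a ridge sum, then so is $\tilde u_i$.

We only use price vectors in $Q=[1/L,L]^m$. For $q\in Q$, every affordable bundle lies in $[0,L]^m$. The bundle $\mathbf 1/(mL)$ is affordable, so $V_i(q)\ge L^{-2}$ by (1). Hence every affordable $\xi$ satisfies
$$0\le\tilde u_i(\xi)-\bar u_i(\xi)\le\eta/L^2\le\eta\,V_i(q). \tag{4}$$
For the two parameter pairs of Lemma 5, it follows that
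$$\bar u_i(d_i(q))\ \ge\ \Big(\frac1{1+\delta}-\eta\Big)V_i(q). \tag{5}$$

**Lemma 9.** *On $Q$, the maps $d_i(q)$ and $H_i(d_i(q))$ are Hölder continuous with exponent $1/2$ and a constant polynomial in $L/\eta$. Both can be computed to within $\zeta$ in time polynomial in $L/\eta$, $1/\zeta$ and the input size.*

*Proof.* On $[0,L]^m$ we have $H_i=O(L)$ by (1). The square roots make $H_i$ strongly concave there, with a modulus that is inverse polynomial in $L/\eta$. So an affordable bundle whose $H_i$-value is within $\beta$ of the optimum lies within distance $\mathrm{poly}(L/\eta)\sqrt\beta$ of $d_i(q)$.

For $q,q'\in Q$ let $t=L\|q-q'\|_\infty$. Then $q\le(1+t)q'$ and $q'\le(1+t)q$. The bundle $d_i(q')/(1+t)$ is affordable at $q$, and by (1) its value is at least $H_i(d_i(q'))/(1+t)$. The same holds with $q$ and $q'$ exchanged. So the two optimal values differ by $O(Lt)$, and $d_i(q')/(1+t)$ is within $O(Lt)$ of optimal at $q$. This proves the continuity claims.

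The integrand defining $H_i$ is nondecreasing in $z$ and is $O(L)$. A Riemann sum with $N$ equal steps therefore approximates $H_i$ to within $O(L/N)$ on $[0,L]^m$. This sum is concave and can be evaluated by the oracle, so the ellipsoid method maximizes it over the budget set to any accuracy [16, Section 4.3]. By the first paragraph, polynomial $N$ suffices. ∎

By computing to within $\zeta/2$ and then adding $\zeta/2$ to every coordinate, we obtain a bundle $\hat d_i$ with $d_i(q)\le\hat d_i\le d_i(q)+\zeta\mathbf 1$. We call this *rounding up with error $\zeta$*. It cannot decrease utility.

**Lemma 10.** *Let $K$ be a rational box or product of simplices, and let $F$ be a vector field on $K$ with $(F(a)-F(a'))\cdot(a-a')\le0$ for all $a,a'\in K$. Suppose that $\Lambda\ge1$ bounds the diameter of $K$, the norm of $F$, and the Hölder constant of $F$ for exponent $1/2$. Then for $\beta\in(0,1]$ we can compute $a\in K$ with*
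$$F(a)\cdot(a'-a)\le\beta\qquad\text{for all } a'\in K,$$
*using $\mathrm{poly}(\Lambda/\beta)$ projections onto $K$ and evaluations of $F$ to accuracy $1/\mathrm{poly}(\Lambda/\beta)$.*

*Proof.* Start at any $a_1\in K$. Let $a_{k+1}$ be the projection onto $K$ of $a_k+h\tilde F_k$, where $\|\tilde F_k-F(a_k)\|\le\zeta\le1$. For each $a'\in K$,
$$\|a_{k+1}-a'\|^2\le\|a_k-a'\|^2-2h\,\tilde F_k\cdot(a'-a_k)+h^2(\Lambda+1)^2 .$$
Summing over $k=1,\dots,T$ gives
$$\frac1T\sum_kF(a_k)\cdot(a'-a_k)\ \le\ \frac{\Lambda^2}{2hT}+\frac{h(\Lambda+1)^2}{2}+\Lambda\zeta\ =:\ \beta'.$$
Let $a$ be the average of $a_1,\dots,a_T$. By monotonicity, $F(a')\cdot(a'-a)\le\beta'$ for every $a'\in K$. Apply this at the point $a+t(a'-a)$, where $0<t\le1$, and use Hölder continuity:
$$F(a)\cdot(a'-a)\le\beta'/t+\Lambda^2\sqrt{t\Lambda}.$$
Choose $t=\beta^2/(4\Lambda^5)$, and then choose $h$, $T$ and $\zeta$ so that $\beta'\le t\beta/2$. ∎

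## 4 Algorithm for Fisher Markets under Concave Utilities

Scale the budgets so that $\sum_ib_i=1$.

> **Mechanism 11.**
>
> 1. Set $(r,Z)=(4,\,1.25)$, $\eta=10^{-5}$, $L=m/\eta$ and $\omega_i=b_i$.
> 2. On $K=\{p:\ p\ge(\eta/m)\mathbf 1,\ \sum_jp_j=1\}$, define the excess demand $E(p)=\sum_ib_i\,d_i(p)-\mathbf 1$.
> 3. Apply Lemma 10 to $E$ with $\beta=\eta$, obtaining prices $p$.
> 4. Round each $d_i(p)$ up with error $\eta$, and set $\hat x_i=b_i\hat d_i$.
> 5. Apply Lemma 2 to $\hat x$ and output the resulting bundles with $p$.

**Theorem 12.** *In every Fisher market with concave utilities, Mechanism 11 computes a $24/23$-approximate equilibrium in polynomial time.*

*Proof.* We have $K\subseteq Q$. By Lemmas 7 and 9, the map $E$ satisfies the hypotheses of Lemma 10 with $\Lambda$ polynomial in $m$. So the mechanism runs in polynomial time.

Every agent spends her budget, so $p\cdot E(p)=0$. Hence $p'\cdot E(p)\le\eta$ for all $p'\in K$. Fix a good $j$, and let $p'$ be $(\eta/m)\mathbf 1$ plus $1-\eta$ in coordinate $j$. Since $E\ge-\mathbf 1$, we get $(1-\eta)E_j(p)\le2\eta$, and so $E_j(p)\le4\eta$.

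Thus $\sum_i\hat x_i\le(1+5\eta)\mathbf 1$ and $p\cdot\hat x_i\le(1+\eta)b_i$. A bundle $b_i\xi$ is affordable for agent $i$ exactly when $p\cdot\xi\le1$. By (5) and Lemma 2, she receives at least a fraction
$$\frac{1/1.0433-\eta}{1+5\eta}>\frac{23}{24}$$
of her optimal utility. ∎

### 4.1 Public Goods

Now suppose that one unit of money is to be divided among $m$ public projects, and that every agent consumes the whole outcome $x$. An outcome is in the *$\alpha$-core* if there is no nonempty $S\subseteq A$ and $y\ge0$ such that $\sum_jy_j\le|S|/n$ and $u_i(y)>\alpha\,u_i(x)$ for all $i\in S$. If $u_i$ is given only on the feasible outcomes, as in [23], we extend it to other vectors $x$ by maximizing over feasible $y\le x$.

**Theorem 13.** *For concave utilities, an outcome in the $24/23$-core can be computed in polynomial time.*

*Proof.* Take $(r,Z)=(4,\,1.25)$, $\eta=10^{-5}$, $L=\max\{m,n,1/\eta\}$ and $\omega_i=1$. We give each agent her own prices. Let
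$$K=\Big\{(p_{ij}):\ p_{ij}\ge\eta/n,\ \ \sum_ip_{ij}=1\text{ for every }j\Big\},\qquad F(p)=\big(d_i(np_i)\big)_{i\in A}.$$
Each $np_i$ lies in $Q$, and $F$ is monotone by Lemma 7. Apply Lemma 10 with $\beta=\eta$ to obtain $p$, and write $d_i=d_i(np_i)$.

We have $F(p)\cdot p=1$. Let $p'\in K$ place all the free mass $1-\eta$ of each project $j$ on an agent with the largest $d_{ij}$. Then $F(p)\cdot p'\le1+\eta$ gives
$$\sum_j\max_id_{ij}\le\frac{1+\eta}{1-\eta}\le1+4\eta.$$
Round each $d_i$ up with error $\eta/m$, and set $x_j=\max_i\hat d_{ij}/(1+5\eta)$. This outcome is feasible, and any remaining money can be spent arbitrarily. By (1) and (5), $\bar u_i(x)\ge\frac{23}{24}V_i(np_i)$ for every $i$.

If $\sum_jy_j\le|S|/n$, then $\sum_{i\in S}p_i\cdot y\le|S|/n$. So some $i\in S$ has $np_i\cdot y\le1$, and for this agent $u_i(y)\le\frac{24}{23}u_i(x)$. ∎

## 5 Algorithm for Markets with Endowments

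**Theorem 14.** *Consider an Arrow-Debreu market in which every utility is a ridge sum.*

1. *An $11/10$-approximate equilibrium can be computed in polynomial time.*
2. *For rational $\epsilon\in(0,1)$, a $(4/3+\epsilon)$-approximate equilibrium with $u_i(x_i)\ge(1-\epsilon)\,u_i(e_i)$ for all $i$ can be computed in time polynomial in the input size and $1/\epsilon$.*

*Proof.* For part 1 take $(r,Z)=(2,\,1.59)$ and $\eta=10^{-5}$. For part 2 take $(r,Z)=(2,2)$ and $\eta=\epsilon/10$. Agents with no endowment receive nothing and can be ignored. Set
$$\omega_i=\sum_je_{ij},\qquad R=\lceil5m/\eta\rceil,\qquad L=R^2,\qquad K=[1,R]^m .$$
Note that $\sum_i\omega_i=m$.

**Demands.** A point $\sigma\in K$ represents the prices $p_j=\sigma_j^2$. Agent $i$ has budget $b_i=p\cdot e_i\in[\omega_i,L\omega_i]$. In her own unit she faces the prices $q_i=\omega_ip/b_i\in Q$: the bundle $\omega_i\xi$ is affordable exactly when $q_i\cdot\xi\le1$. She trades a fraction $\pi_i$ of her endowment and keeps the rest, so her bundle is
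$$x_i(\sigma)=(1-\pi_i)\,e_i+\pi_i\,\omega_i\,d_i(q_i).$$
In part 1 we set $\pi_i=1$. In part 2 she trades only when this is certain to benefit her. With $c_i=\bar u_i(e_i/\omega_i)$ and $W_i=H_i(d_i(q_i))/2$, we set
$$\pi_i=\min\Big\{1,\ \max\Big\{0,\ \frac{L^2}{\eta}(W_i-c_i)-1\Big\}\Big\}.$$
In both parts, $\pi_i$ is a nondecreasing function of $H_i(d_i(q_i))$, and $p\cdot x_i(\sigma)=b_i$. The excess demand $E(\sigma)=\sum_ix_i(\sigma)-\mathbf 1$ therefore satisfies
$$E\ge-\mathbf 1,\qquad\sum_j\sigma_j^2E_j(\sigma)=0. \tag{6}$$

**Monotonicity.** We claim that the field $F_j(\sigma)=\sigma_jE_j(\sigma)$ is monotone. Take $\sigma,\sigma'\in K$, and use primes for the quantities at $\sigma'$. Define
$$N_i=\sum_j\sigma_j\sigma_j'\big(\omega_id_{ij}(q_i)-e_{ij}\big),\qquad N_i'=\sum_j\sigma_j\sigma_j'\big(\omega_id_{ij}(q_i')-e_{ij}\big).$$
By (6),
$$(F(\sigma)-F(\sigma'))\cdot(\sigma-\sigma')=-\sum_i(\pi_iN_i+\pi_i'N_i').$$
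We have $\omega_i\sigma_j\sigma_j'=\sqrt{b_ib_i'}\sqrt{q_{ij}q_{ij}'}$, and Cauchy-Schwarz gives $\sum_j\sigma_j\sigma_j'e_{ij}\le\sqrt{b_ib_i'}$. Hence
$$N_i\ge\sqrt{b_ib_i'}\,\Big(\sqrt{q_iq_i'}\cdot d_i(q_i)-1\Big),$$
and likewise for $N_i'$ with $d_i(q_i')$.

Fix $i$. By symmetry, assume that $H_i(d_i(q_i))\ge H_i(d_i(q_i'))$, so that $\pi_i\ge\pi_i'$. Lemma 8 gives $N_i+N_i'\ge0$ and $N_i\ge0$. Therefore
$$\pi_iN_i+\pi_i'N_i'=\pi_i'(N_i+N_i')+(\pi_i-\pi_i')N_i\ge0,$$
which proves the claim.

**Market clearing.** The map $\sigma\mapsto q_i$ has a Lipschitz constant polynomial in $L$. By Lemma 9, $F$ satisfies the remaining hypotheses of Lemma 10 with $\Lambda$ polynomial in $L/\eta$. Apply that lemma with $\beta=1$ to obtain $\sigma$. Varying one coordinate at a time gives
$$(s-\sigma_j)\,\sigma_jE_j\le1\qquad\text{for all } j \text{ and all } s\in[1,R]. \tag{7}$$

If $E_k<0$, then $\sigma_k^2|E_k|\le4$. For $\sigma_k\le2$ this follows from $|E_k|\le1$. For $\sigma_k>2$ it follows from $\sigma_k^2\le2\sigma_k(\sigma_k-1)$ and (7) with $s=1$. By (6), every good $j$ then has $\sigma_j^2E_j\le4m$. Now (7) with $s=R$ gives $R\sigma_jE_j\le1+4m$, so $E_j\le\eta$.

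Round each $x_i(\sigma)/\omega_i$ up with error $\eta/L^2$, and multiply by $\omega_i$ to obtain $\hat x_i$. Then $\sum_i\hat x_i\le(1+2\eta)\mathbf 1$ and $p\cdot\hat x_i\le(1+\eta)b_i$. Lemma 2 makes budgets and market clearing exact, and loses at most a factor $1+2\eta$ in utility.

**Utilities in part 1.** By (5), each agent receives at least a fraction
$$\frac{1/1.0996-\eta}{1+2\eta}>\frac{10}{11}$$
of her optimal utility.

**Utilities in part 2.** Here $H_i(\xi)/2$ is the average of $\tilde u_i(z\xi)$ over $z\in[0,2]$. Jensen's inequality bounds this average above by $\tilde u_i(\xi)$. Since $\tilde u_i(z\xi)\ge\min\{z,1\}\,\tilde u_i(\xi)$, it is at least $\frac34\tilde u_i(\xi)$. Writing $V_i=V_i(q_i)$ and using (4), we obtain
$$W_i\ge\tfrac34V_i,\qquad\bar u_i(d_i(q_i))\ge W_i-\eta/L^2 .$$

If $\pi_i>0$, then $W_i>c_i+\eta/L^2$, so $\bar u_i(d_i(q_i))>c_i$. By concavity, $\bar u_i(x_i(\sigma)/\omega_i)\ge c_i$ for every value of $\pi_i$.

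If $\pi_i=1$, this utility is at least $(\frac34-\eta)V_i$. If $\pi_i<1$, it is at least $c_i>W_i-2\eta/L^2\ge(\frac34-2\eta)V_i$. After the loss from Lemma 2, both guarantees follow from
$$\frac{1}{1+2\eta}\ge1-\epsilon,\qquad\frac{1+2\eta}{3/4-2\eta}\le\frac43+\epsilon .\qquad∎$$

### 5.1 Consequences for One-Sided Matching Markets

**Corollary 15.** *In an ADHZ market with arbitrary cardinal utilities, each of the following can be computed in polynomial time.*

1. *A Pareto optimal outcome that is $11/10$-core stable, and hence $1/11$-individually rational.*
2. *If all endowments are equal, a Pareto optimal outcome that is $24/23$-core stable.*
3. *A Pareto optimal outcome that is $\epsilon$-individually rational and $(4/3+\epsilon)$-core stable. Here the time is also polynomial in $1/\epsilon$.*

*Proof.* Give the agents the ridge sums (2), and compute an $\alpha$-approximate equilibrium $(x,p)$. For items 1 and 3 use Theorem 14. For item 2 use Theorem 12 with $b_i=1/n$, which equals $p\cdot e_i$ because the prices sum to one.

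Let $y_i\le x_i$ attain the maximum in (2). The row and column sums of $y$ are at most one, so $y$ can be completed to a fractional perfect matching. By linear programming, maximize $\sum_iv_i\cdot x_i^*$ over fractional perfect matchings $x^*$ with $v_i\cdot x_i^*\ge v_i\cdot y_i$ for all $i$. The result is Pareto optimal and gives each agent at least $u_i(x_i)$.

Suppose that a coalition $S$ divides its endowment into bundles $y_i'$ of at most one unit each. Then $\sum_{i\in S}p\cdot y_i'\le\sum_{i\in S}p\cdot e_i$, so some member $i$ can afford $y_i'$. For this member,
$$v_i\cdot y_i'=u_i(y_i')\le\alpha\,u_i(x_i)\le\alpha\,v_i\cdot x_i^* .$$
Thus $x^*$ is $\alpha$-core stable. Coalitions of size one give the individual rationality claim in item 1. In item 3 it follows from Theorem 14, because $u_i(e_i)=v_i\cdot e_i$. ∎

**Remark 16.** If agents may remain unmatched, the partial matching $y$ is also envy-free up to the factor $\alpha$ among agents with the same endowment, since such agents can afford each other's bundles. We do not claim that this survives the final linear program.

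## 6 Discussion

Given [9, 21], the best factor achievable in polynomial time for concave Fisher markets is strictly above $1$ unless PPAD has polynomial time algorithms. By Theorem 12 it is at most $24/23$. What is its exact value?

Theorem 14 uses the structure of ridge sums, and it does not cover Leontief utilities. Is any constant factor achievable for Arrow-Debreu markets with arbitrary concave utilities?

For matching markets, can a comparable multiplicative guarantee be supported by prices at which every agent buys exactly one unit? With endowments, how close to $1$ can the core factor be if individual rationality must hold exactly?

## References

[1] M. Braverman, J. Liu, E. Xue, C. Zhou. Hardness of approximate Hylland-Zeckhauser equilibria. arXiv:2606.00951, 2026.

[2] M. Braverman, J. Liu, E. Xue, C. Zhou. Stronger core results with multidimensional prices. arXiv:2603.17862, 2026.

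[3] X. Chen, D. Dai, Y. Du, S.-H. Teng. Settling the complexity of Arrow-Debreu equilibria in markets with additively separable utilities. FOCS, 2009.

[4] T. Chen, X. Chen, B. Peng, M. Yannakakis. Computational hardness of the Hylland-Zeckhauser scheme. SODA, 2022.

[5] X. Chen, S.-H. Teng. Spending is not easier than trading: on the computational equivalence of Fisher and Arrow-Debreu equilibria. ISAAC, 2009.

[6] B. Codenotti, B. McCune, S. Penumatcha, K. Varadarajan. Market equilibrium for CES exchange economies: existence, multiplicity, and computation. FSTTCS, 2005.

[7] B. Codenotti, B. McCune, K. Varadarajan. Market equilibrium via the excess demand function. STOC, 2005.

[8] G. Birkhoff. Tres observaciones sobre el álgebra lineal. *Univ. Nac. Tucumán Rev. Ser. A* 5, 1946.

[9] A. Deligkas, J. Fearnley, A. Hollender, T. Melissourgos. Fisher markets with approximately optimal bundles and the need for a PCP theorem for PPAD. arXiv:2604.27276, 2026.

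[10] F. Echenique, A. Miralles, J. Zhang. Constrained pseudo-market equilibrium. *American Economic Review* 111, 2021.

[11] Y. Filmus, J. Ward. Monotone submodular maximization over a matroid via non-oblivious local search. *SIAM Journal on Computing* 43, 2014.

[12] J. Garg, Y. Tao, L. A. Végh. Approximating competitive equilibrium by Nash welfare. SODA, 2025.

[13] J. Garg, T. Tröbst, V. V. Vazirani. One-sided matching markets with endowments: equilibria and algorithms. arXiv:2009.10320, 2020.

[14] M. Hosseini, V. V. Vazirani. Nash-bargaining-based models for matching markets: one-sided and two-sided; Fisher and Arrow-Debreu. ITCS, 2022.

[15] A. Hylland, R. Zeckhauser. The efficient allocation of individuals to positions. *Journal of Political Economy* 87, 1979.

[16] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.

[17] Z. Liu, Y. Tao, Y. Yan. Settling the complexity of Hylland-Zeckhauser equilibria. arXiv:2606.06317, 2026.

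[18] G. J. Minty. Monotone (nonlinear) operators in Hilbert space. *Duke Mathematical Journal* 29, 1962.

[19] L. G. Mitjushin, V. M. Polterovich. Criteria for monotonicity of demand functions. *Ekonomika i Matematicheskie Metody* 14, 1978.

[20] K. Munagala, Y. Shen, K. Wang, Z. Wang. Approximate core for committee selection via multilinear extension and market clearing. SODA, 2022.

[21] OpenAI. The PCP-for-PPAD conjecture: a quasilinear reduction. Preprint, github.com/openai/math, 2026.

[22] I. Panageas, A. Shein, S. Taherijam, V. V. Vazirani. Exploring the tractability frontier of Hylland-Zeckhauser models. arXiv:2610.35848, 2026.

[23] S. Pyne, P. Verma. Approximating the core: algorithms, hardness, and applications to pluralistic alignment. arXiv:2612.10875, 2026.

[24] T. Tröbst, V. V. Vazirani. Cardinal-utility matching markets: the quest for envy-freeness, Pareto-optimality, and efficient computability. arXiv:2402.08851, 2024.

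[25] V. V. Vazirani, M. Yannakakis. Market equilibrium under separable, piecewise-linear, concave utilities. *Journal of the ACM* 58, 2011.

[26] V. V. Vazirani, M. Yannakakis. Computational complexity of the Hylland-Zeckhauser mechanism for one-sided matching markets. *SIAM Journal on Computing* 54, 2025.

[27] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML, 2003.
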